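\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CH}{\mathcal{H}}

\begin{document}

\title{Cliques in graphs of given minimum degree:\\ Lo's conjecture and perfect stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Lo's conjecture on the minimum number of $r$-cliques in a graph of given order and minimum degree, for all values of the parameters and including the cases of equality. It follows from a version of the clique density theorem in which both the size and the minimum degree are prescribed: below the edge density at which the usual extremal graphs satisfy the degree condition, the extremal function follows its tangent line. We also prove a stability theorem for Lo's problem, in which the number of edits is linear in the number of extra cliques.
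\end{abstract}

\section{Introduction and notation}

The Erd\H{o}s--Rademacher problem~\cite{Erdos55} asks how few copies of $K_r$ a graph with given numbers of vertices and edges can contain. Bollob\'as~\cite{Bollobas76} found the best convex lower bound by means of Zykov's symmetrisation~\cite{Zykov49}. Lov\'asz and Simonovits~\cite{LS83} conjectured that the minimum is asymptotically attained by a complete partite graph whose parts are all equal, apart from one which may be smaller. This was proved by Razborov~\cite{Razborov08} for $r=3$, by Nikiforov~\cite{Nikiforov11} for $r=4$ and by Reiher~\cite{Reiher16} in general, and is now called the \emph{clique density theorem}. Later work described the almost extremal graphs~\cite{PR17,KLPS20}, gave exact results for triangles~\cite{LPS20}, and replaced the number of edges by another clique count~\cite{LLZ26,MWZ26}.

Except at the Tur\'an densities, these extremal graphs are far from regular. A bound on the minimum degree should therefore force more cliques than the same bound on the average degree. Lo~\cite{Lo12} made a precise conjecture to this effect, in which the extremal graphs are in general not complete partite. In this paper we prove his conjecture. More generally, we solve the problem in which the number of edges and the minimum degree are both given.

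\subsection{The statement of the main result}

We write $\kappa_r(G)$ for the number of $r$-cliques in a graph $G$, and $e(G):=\kappa_2(G)$. The \emph{join} of vertex-disjoint graphs is formed by adding all edges between different graphs. Given integers $n>\delta\ge1$, define integers $b,p,s$ by
\begin{equation}\label{eq:param}
b:=n-\delta,\qquad n=pb+s,\qquad 0<s\le b.
\end{equation}
Then $p\ge1$. An $n$-vertex graph has minimum degree at least $\delta$ if and only if each vertex has at most $b$ non-neighbours, itself included.

\begin{definition}[The family $\CH(n,\delta)$]
A graph belongs to $\CH(n,\delta)$ if it is the join of $p-1$ independent sets of size $b$ and a triangle-free graph $J$ with $b+s$ vertices and minimum degree at least $s$.
\end{definition}

Every such graph has order $n$ and minimum degree at least $\delta$. If $J$ has $m$ edges, then the number of $r$-cliques is
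$$
\ell_r(m):=\binom{p-1}{r}b^r+\binom{p-1}{r-1}b^{r-1}(b+s)+\binom{p-1}{r-2}b^{r-2}m.
$$
Here $m\ge m_0:=s(b+s)/2$, with equality when $J$ is $s$-regular. In this notation, Lo's conjecture is as follows.

\begin{conjecture}[Lo~\cite{Lo12}]\label{cj:Lo}
Let $r\ge3$ and let $G$ be an $n$-vertex graph with minimum degree at least $\delta$. Then $\kappa_r(G)\ge\ell_r(m_0)$. For $r\le p+1$, equality holds if and only if $G$ is a member of $\CH(n,\delta)$ in which $J$ is $s$-regular.
\end{conjecture}

Lo~\cite{Lo12} dealt with the range $\delta\le4n/5$ and with some further cases, including that of $K_{p+2}$-free graphs. Recently Chen, Gong, Lu, Tu and Yuan~\cite{CGLTY26} studied the maximum number of triangles in regular graphs, and obtained a lower bound on the number of independent triples in such graphs. After complementation, this concerns the case where $r=3$ and $G$ is regular, for which we claim no novelty. As far as we know, the conjecture was open in general for every $r\ge3$.

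Our main result says that the formula $\ell_r(m)$ is a lower bound throughout the range $m_0\le m\le bs$.

\begin{theorem}\label{thm:main}
Let $r\ge3$ and let $G$ be an $n$-vertex graph with minimum degree at least $\delta$. Define $m$ by $e(G)=\ell_2(m)$.
\begin{itemize}
\item[(i)] If $m\le bs$, then $\kappa_r(G)\ge\ell_r(m)$.
\item[(ii)] If $m<bs$ and $r\le p+1$, then $\kappa_r(G)=\ell_r(m)$ if and only if $G\in\CH(n,\delta)$.
\end{itemize}
\end{theorem}

There is no assumption that $n$ is large. The bound is attained for every integer $m$ with $s\lceil(b+s)/2\rceil\le m\le bs$, by taking $J$ to be a suitable bipartite graph with nearly equal sides.

The value $m=bs$ corresponds to the complete partite graph with $p$ parts of size $b$ and one part of size $s$. If $s<b$, then $\ell_r$ is the tangent to Reiher's bound at this point. For $m\ge bs$, the extremal graphs of the clique density theorem have parts of size at most $b$, up to rounding, so the degree condition has no asymptotic effect. Thus the two theorems together give the minimum density of $K_r$ for every edge density and every lower bound on the minimum degree.

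\subsection{Applications to the minimum degree problem}

Taking the smallest possible $m$ leads to the following.

\begin{theorem}\label{thm:Lo}
Conjecture~\ref{cj:Lo} holds for all $r\ge3$ and $n>\delta\ge1$.
\end{theorem}

So the minimum number of $r$-cliques is exactly $\ell_r(m_0)$ when $b+s$ is even, and it is always $\ell_r(m_0)+O_r(n^{r-1})$.

Cutler and Radcliffe~\cite{CR14} showed that a disjoint union of copies of $K_b$ has the fewest independent sets of each size among $(b-1)$-regular graphs of the same order. Applying Theorem~\ref{thm:Lo} to the complement gives a bound that does not require $b$ to divide $n$.

\begin{corollary}
Let $n=pb+s$ with $p\ge1$ and $0<s\le b$. The independence polynomial of every $n$-vertex graph with maximum degree less than $b$ is, coefficient by coefficient, at least
$$
(1+bz)^{p-1}\left(1+(b+s)z+\tfrac12s(b+s)z^2\right).
$$
If $b+s$ is even, then some such graph has exactly this independence polynomial.
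\end{corollary}

A problem is called \emph{perfectly stable} if the distance of a graph from the extremal structure is bounded by a constant times its distance from the extremal value; see~\cite{LPSS23}. We prove a statement of this kind, in which the last part is measured by its number of triangles.

\begin{theorem}\label{thm:stab}
For all integers $p,r$ with $3\le r\le p+1$ and every $\gamma>0$, there is $C$ such that the following holds for all $\eps\ge0$. Let $n=pb+s$ with $\gamma b\le s\le(1-\gamma)b$. Let $G$ be an $n$-vertex graph with minimum degree at least $n-b$ and $\kappa_r(G)\le\ell_r(m_0)+\eps n^r$. Then, by changing at most $C\eps n^2$ adjacencies, one can turn $G$ into the join of $p-1$ independent sets of size $b$ and a graph with at most $C\eps n^3$ triangles.
\end{theorem}

Our approach has some resemblance to that of Liu, Pikhurko, Sharifzadeh and Staden~\cite{LPSS23}. They symmetrise a graph gradually, without worsening the objective, and stop when a chosen threshold is reached. They then obtain perfect stability from \emph{strictness}, which means that each atypical vertex or pair has a definite first-order cost. Their theorem does not apply here, because cloning a vertex can violate the degree condition. We use an operation that preserves this condition, namely lowering the weight of a vertex. We stop when $m$ reaches $bs$, where Reiher's theorem takes over. Strictness estimates for vertices and pairs then give the cases of equality and Theorem~\ref{thm:stab}.

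If no vertex can be lowered, we use induction on neighbourhoods and a counting identity. This follows the strategy of Razborov~\cite{Razborov08}, and Lemma~\ref{lm:ident}(iii) is an exact form of the type of inequality that he used. Passing between triangles and larger cliques through neighbourhoods also appears in~\cite{KLPS20}. Razborov can assume that no edge lies in too many triangles, since such an edge could be deleted. Under a degree condition this is not allowed, and these edges, which Lo~\cite{Lo12} calls \emph{heavy}, are the main obstacle. Our new ingredient is a correction term in the induction hypothesis. It shows that a heavy edge forces enough extra triangles in the neighbourhoods of its two ends to cancel the error it causes.

\subsection{Structure of the paper}

Section~\ref{sec:weighted} introduces weighted graphs and records what we need from the clique density theorem, the only substantial result that we quote. In Section~\ref{sec:deriv} we define vertex derivatives, prove three identities and restate Theorem~\ref{thm:main} as Theorem~\ref{thm:w}. The correction term is the subject of Section~\ref{sec:corr}. Theorem~\ref{thm:w} is proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:Lo} and~\ref{thm:stab} in Section~\ref{sec:app}. We end with some open questions in Section~\ref{sec:end}.

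For a real number $y$ we write $y_+:=\max\{y,0\}$ and $y_-:=\max\{-y,0\}$. The coefficient of $z^r$ in a polynomial $P$ is denoted by $[z^r]P$.

\section{Weighted graphs}\label{sec:weighted}

A \emph{weighted graph} is a finite simple graph $G=(V,E)$ with a weight $x_v>0$ on each vertex. We write $x(A):=\sum_{v\in A}x_v$ and $\nu=\nu(G):=x(V)$. Now $\kappa_r(G)$ denotes the sum of $\prod_{v\in S}x_v$ over all $r$-cliques $S$. Thus $\kappa_0(G)=1$ and $\kappa_1(G)=\nu$, and again $e(G):=\kappa_2(G)$. The \emph{clique polynomial} of $G$ is $\sum_r\kappa_r(G)z^r$. It is multiplicative under joins.

We abbreviate $\kappa_r(G[A])$ to $\kappa_r(A)$, and similarly for $e(A)$. For disjoint sets $A$ and $B$, let $\overline e(A,B)$ be the sum of $x_vx_w$ over non-adjacent $v\in A$ and $w\in B$. The \emph{degree} of $v$ is $d(v):=x(N(v))$ and its \emph{link} is $G_v:=G[N(v)]$. Note that
\begin{equation}\label{eq:sumlinks}
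\sum_vx_v\kappa_{r-1}(G_v)=r\kappa_r(G).
\end{equation}
A vertex whose weight is lowered to $0$ is deleted.

\subsection{Admissible graphs and the excess}

The \emph{surplus} of a vertex $v$ is $f(v)=f_G(v):=d(v)-\nu+1$. So $1-f(v)$ is the total weight of the non-neighbours of $v$, including $v$, and in particular $f(v)<1$. Put $f(A):=\sum_{v\in A}x_vf(v)$ and $f(G):=f(V)$. We call $G$ \emph{admissible} if $f(v)\ge0$ for all $v$. Lowering weights preserves admissibility, so the links of an admissible graph are admissible.

\begin{definition}[Excess]
For an integer $q\ge0$ and any weighted graph $G$, put
$$
\theta_q:=\nu-q-1,\qquad \mu_q:=e(G)-\binom q2-q(\nu-q),\qquad \sigma_q:=\theta_q-\mu_q,
$$
and
\begin{align}
P_q(G;z)&:=(1+z)^q\left(1+(1+\theta_q)z+\mu_qz^2\right)\nonumber\\
&\phantom{:}=(1+z)^{q+1}(1+\theta_qz)-\sigma_qz^2(1+z)^q.\label{eq:P}
\end{align}
The \emph{excess} of $G$ is $\xi_{q,r}(G):=\kappa_r(G)-[z^r]P_q(G;z)$.
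\end{definition}

We write $\theta$ and $\sigma$ for $\theta_q(G)$ and $\sigma_q(G)$ when $q$ and $G$ are clear. The definitions are chosen so that $\xi_{q,r}(G)=0$ for $r\le2$. Hence, if the clique polynomial of $G$ is $(1+z)^q$ times a polynomial of degree at most $2$, then $\xi_{q,r}(G)=0$ for all $r$. Since $2e(G)=\nu(\nu-1)+f(G)$, every weighted graph satisfies
\begin{equation}\label{eq:musigma}
2\mu_q=\theta(1+\theta)+f(G)\qquad\text{and}\qquad 2\sigma=\theta(1-\theta)-f(G).
\end{equation}

\begin{definition}[The classes $\CA_q$ and $\CS_q$]
Let $\CA_q$ consist of the admissible weighted graphs with $0\le\theta_q\le1$. Let $\CS_q$ consist of those $G\in\CA_q$ with $\sigma_q(G)\ge0$.
\end{definition}

By~\eqref{eq:musigma}, an admissible graph has $\sigma\le1/8$, and it has $0<\theta<1$ whenever $\sigma>0$. This gives the following observation.
\begin{itemize}
\item[$(*)$] If the weights of $G\in\CS_q$ are lowered continuously, then the graph stays in $\CS_q$ up to and including the first moment at which $\sigma=0$.
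\end{itemize}

\subsection{The clique density theorem}

Given $\nu>0$ and $t>0$, consider the weighted complete graph with $j:=\lfloor\nu/t\rfloor$ vertices of weight $t$ and one of weight $\nu-jt$. Its value of $\kappa_r$ is
$$
T_r(t):=\binom jrt^r+\binom j{r-1}t^{r-1}(\nu-jt).
$$

\begin{theorem}[Reiher~\cite{Reiher16}]\label{thm:Reiher}
Let $r\ge2$ and $0<t\le\nu$. Every weighted graph $G$ of total weight $\nu$ with $e(G)\ge T_2(t)$ satisfies $\kappa_r(G)\ge T_r(t)$.
\end{theorem}

This weighted form follows from the usual one by taking blow-ups, since the bound is continuous in the edge density. We will use it through the next lemma.

\begin{lemma}\label{lm:dense}
Let $r\ge2$ and $G\in\CA_q$, and suppose that $g:=-\sigma_q(G)\ge0$. Then
\begin{itemize}
\item[(i)] $\xi_{q,r}(G)+\binom q{r-2}g\ge2^{2-r}\binom q{r-2}\min\{g,\frac15\}$;
\item[(ii)] if $\theta<1$, then $\xi_{q,r}(G)\ge-4r\binom q{r-2}g^2/(1-\theta)^2$.
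\end{itemize}
In particular, $\xi_{q,r}(G)\ge0$ if $\sigma_q(G)=0$.
\end{lemma}

\begin{proof}
We have $T_r(1)=[z^r](1+z)^{q+1}(1+\theta z)$. So~\eqref{eq:P} gives
$$
e(G)=T_2(1)+g\qquad\text{and}\qquad\xi_{q,r}(G)+\binom q{r-2}g=\kappa_r(G)-T_r(1).
$$
The functions $T_r$ are continuous, and for $\nu/(j+1)<t<\nu/j$ we have
$$
T_2'(t)=j(\nu-(j+1)t)<0\qquad\text{and}\qquad T_r'(t)=\binom{j-1}{r-2}t^{r-2}\,T_2'(t).
$$
If $t<1$, then $j\ge q+1$ here. As $t\to0$ we have $T_2(t)\to\nu^2/2>e(G)$, so there is $t_1\in(0,1]$ with $T_2(t_1)=e(G)$. By Theorem~\ref{thm:Reiher} and integration, every $t\in[t_1,1]$ satisfies
\begin{equation}\label{eq:growth}
\kappa_r(G)-T_r(1)\ge T_r(t)-T_r(1)\ge\binom q{r-2}t^{r-2}\left(T_2(t)-T_2(1)\right).
\end{equation}

For (i), take $t=\max\{t_1,\frac12\}$. Comparing the sums of the squared weights shows that
$$
T_2(\tfrac12)-T_2(1)\ge\tfrac12\left(q+1+\theta^2-\tfrac\nu2\right)\ge\tfrac7{32}>\tfrac15,
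$$
and (i) follows.

For (ii), let $t_0:=\nu/(q+2)$. On $[t_0,1]$ the function $-T_2'$ increases linearly from $0$ to $(q+1)(1-\theta)$. So $g\ge(1-\theta)(1-t_1)/2$ if $t_1\ge t_0$, and otherwise $g\ge(q+1)(1-\theta)(1-t_0)/2\ge(1-\theta)^2/4$. In both cases $1-t_1\le4g/(1-\theta)^2$. Now take $t=t_1$ in~\eqref{eq:growth} and use $1-t_1^{r-2}\le r(1-t_1)$.
\end{proof}

\section{Derivatives and a restatement of the main result}\label{sec:deriv}

\subsection{Definitions and notation}

As in the weighted form of symmetrisation due to Motzkin and Straus~\cite{MS65}, each clique count is an affine function of any single weight $x_v$. Hence so is the excess.

\begin{definition}[$\nabla_r$ and heavy vertices]
Fix $q\ge0$ and a weighted graph $G$. For a vertex $v$ and $r\ge3$, let
$$
\nabla_r(v):=\frac{\partial\xi_{q,r}(G)}{\partial x_v}=\kappa_{r-1}(G_v)-\binom q{r-1}-\binom q{r-2}(d(v)-q).
$$
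Let $h(v):=d(v)-q-1$, and call $v$ \emph{heavy} if $h(v)>0$.
\end{definition}

Lowering $x_v$ by $t$ subtracts $t\nabla_r(v)$ from $\xi_{q,r}$ and adds $th(v)$ to $\sigma_q$.

A link can be measured with either of the parameters $q$ and $q-1$. Directly from the definitions, we have
\begin{equation}\label{eq:linkq}
\begin{gathered}
\theta_q(G_v)=h(v),\qquad\mu_q(G_v)=\nabla_3(v),\\
\nabla_r(v)=\xi_{q,r-1}(G_v)+\binom q{r-3}\nabla_3(v).
\end{gathered}
\end{equation}
If $q\ge1$ then, using~\eqref{eq:P}, we also have
\begin{equation}\label{eq:linkq-1}
\begin{gathered}
\theta_{q-1}(G_v)=1+h(v),\qquad\sigma_{q-1}(G_v)=-\nabla_3(v),\\
\nabla_r(v)=\xi_{q-1,r-1}(G_v)+\binom{q-1}{r-3}\nabla_3(v).
\end{gathered}
\end{equation}

Suppose that $G\in\CA_q$, so that $q\le d(v)<q+2$. If $v$ is heavy, then $G_v\in\CA_q$, and $\nabla_3(v)=\mu_q(G_v)>0$ by~\eqref{eq:musigma}. If $v$ is not heavy and $q\ge1$, then $G_v\in\CA_{q-1}$. Therefore
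\begin{equation}\label{eq:sparselink}
G_v\in\CS_{q-1}\qquad\text{whenever }G\in\CA_q,\ q\ge1\text{ and }\nabla_3(v)\le0.
\end{equation}

For an edge $vw$, let $d(vw):=x(N(v)\cap N(w))$ and put
$$
a(vw):=d(vw)-q,\qquad c(vw):=\nu-d(v)-d(w)+d(vw).
$$
Thus $a(vw)$ is the value of $h(w)$ computed in $G_v$ with parameter $q-1$. The number $c(vw)\ge0$ is the weight of the vertices adjacent to neither $v$ nor $w$. These are exactly the non-neighbours of $w$ that are lost on passing to $G_v$, so
\begin{equation}\label{eq:flink}
f_{G_v}(w)=f(w)+c(vw).
\end{equation}

Let $K_v:=V\setminus N(v)$ and
$$
\rho(v):=\overline e(K_v,N(v))=\sum_{w\in N(v)}x_wc(vw).
$$
Symmetrising $G$ at $v$, that is, turning every vertex of $K_v$ into a clone of $v$, changes pairs of total weight $e(K_v)+\rho(v)$. Summing~\eqref{eq:flink} over $w$, and counting the non-neighbours of the vertices of $K_v$, we obtain respectively
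\begin{align}
f(G_v)&=f(N(v))+\rho(v),\label{eq:fGv}\\
\rho(v)&=x(K_v)\left(1-x(K_v)\right)-f(K_v)+2e(K_v).\label{eq:rho}
\end{align}

\subsection{Three identities}

Let $R(G)\ge0$ be the sum, over all triangles $uvw$, of $x_ux_vx_w$ times the weight of the vertices adjacent to none of $u,v,w$.

\begin{lemma}\label{lm:ident}
For all $q\ge1$ and $r\ge3$, every weighted graph $G$ satisfies
\begin{itemize}
\item[(i)] $\displaystyle r\,\xi_{q,r}(G)=\sum_vx_v\xi_{q-1,r-1}(G_v)+3\binom{q-1}{r-3}\xi_{q,3}(G)$;
\item[(ii)] $\displaystyle\sum_vx_v\nabla_3(v)=3\xi_{q,3}(G)-q\sigma_q(G)$;
\item[(iii)] $\displaystyle\nu\,\xi_{q,3}(G)=\sum_vx_v\bigl(\xi_{q-1,3}(G_v)-f(v)\nabla_3(v)\bigr)-\sum_{vw\in E}x_vx_wa(vw)c(vw)+R(G)$.
\end{itemize}
\end{lemma}

\begin{proof}
The polynomial $Q(z):=\sum_vx_vP_{q-1}(G_v;z)-\frac{d}{dz}P_q(G;z)$ is $(1+z)^{q-1}$ times a polynomial of degree at most $2$. By~\eqref{eq:sumlinks}, for all $j\ge1$ we have
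$$
[z^{j-1}]Q=j\,\xi_{q,j}(G)-\sum_vx_v\xi_{q-1,j-1}(G_v).
$$
This vanishes for $j=1,2$ and equals $3\xi_{q,3}(G)$ for $j=3$. So $Q(z)=3\xi_{q,3}(G)z^2(1+z)^{q-1}$, which proves (i).

For (ii) and (iii), write $A\equiv B$ if $A-B$ is a polynomial in $\nu$ and $e(G)$ whose coefficients depend only on $q$. Abbreviate $\kappa_j:=\kappa_j(G)$. We have $\xi_{q,j}(G)\equiv\kappa_j$ and $\nabla_3(v)=e(G_v)-qd(v)+\binom{q+1}2$. Hence both sides of (ii) are $\equiv3\kappa_3$. Put
$$
S_1:=\sum_vx_vd(v)e(G_v),\qquad S_2:=\sum_vx_vd(v)^2,\qquad S_3:=\sum_{vw\in E}x_vx_wd(vw)^2.
$$
Then
\begin{align*}
\sum_vx_v\xi_{q-1,3}(G_v)&\equiv4\kappa_4-3(q-1)\kappa_3,\\
\sum_vx_vf(v)\nabla_3(v)&\equiv S_1-qS_2-3(\nu-1)\kappa_3,\\
\sum_{vw\in E}x_vx_wa(vw)c(vw)&\equiv S_3-2S_1+qS_2+3(\nu-q)\kappa_3,\\
R(G)&=\nu\kappa_3-S_1+S_3-4\kappa_4.
\end{align*}
The first line is (i) with $r=4$, the next two come from expanding the products, and the last is inclusion--exclusion. It follows that both sides of (iii) are $\equiv\nu\kappa_3$.

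So in each of (ii) and (iii), the difference of the two sides is a fixed polynomial in $(\nu,e(G))$. To see that it is zero, let $G$ be complete, with $q$ vertices of weight $1$ and two further vertices of arbitrary positive weights. The resulting pairs $(\nu,e(G))$ cover an open set. For such $G$, all of $\xi_{q,3}(G)$, $\xi_{q-1,3}(G_v)$, $c(vw)$ and $R(G)$ vanish. The first $q$ vertices have $f(v)=0$ and $\nabla_3(v)=-\sigma_q(G)$, and the other two have $\nabla_3(v)=0$. Thus (ii) and (iii) hold for these graphs, and hence for all weighted graphs.
\end{proof}

\subsection{Main result}

The weighted version of Theorem~\ref{thm:main} reads as follows.

\begin{theorem}\label{thm:w}
Let $q\ge0$, $r\ge3$ and $G\in\CS_q$.
\begin{itemize}
\item[(i)] We have $\xi_{q,r}(G)\ge0$.
\item[(ii)] If $\sigma_q(G)>0$, $r\le\max\{3,q+2\}$ and $\xi_{q,r}(G)=0$, then $G$ is the join of $q$ independent sets of weight $1$ and a triangle-free graph.
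\end{itemize}
\end{theorem}

To deduce Theorem~\ref{thm:main}, give every vertex weight $1/b$ and let $q:=p-1$. The resulting weighted graph $G^*$ lies in $\CA_q$ and satisfies
\begin{equation}\label{eq:translate}
\begin{gathered}
\theta=\frac sb,\qquad\sigma=\frac{bs-m}{b^2},\qquad f(G^*)=\frac{2(m-m_0)}{b^2},\\
\xi_{q,r}(G^*)=\frac{\kappa_r(G)-\ell_r(m)}{b^r}.
\end{gathered}
\end{equation}
Both parts of Theorem~\ref{thm:main} follow. In part (ii), the triangle-free graph has minimum degree at least $s$ because $G$ has minimum degree at least $\delta$.

\section{The correction term}\label{sec:corr}

Suppose that $G\in\CS_q$ and $\nabla_3(v)\le0$ for all $v$. By induction, the only terms on the right of Lemma~\ref{lm:ident}(iii) that can be negative come from edges $vw$ with $a(vw)>0$. For such an edge, $w$ is a heavy vertex of $G_v$. This suggests proving a stronger bound for graphs with heavy vertices.

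\begin{definition}[$\Phi_q$ and $\psi_q$]
For an admissible weighted graph $G$, let
$$
\Phi_q(G):=\frac12\sum_vx_vf(v)h(v)_+\qquad\text{and}\qquad\psi_q(G):=\xi_{q,3}(G)-\Phi_q(G).
$$
\end{definition}

We will show that $\psi_q\ge0$ on $\CS_q$. The first of the next two lemmas says that $\Phi_q$ is large enough to absorb the negative terms. The second says that it is small enough to be paid for by deleting heavy vertices.

\begin{lemma}\label{lm:key}
If $q\ge1$ and $G$ is admissible, then
$$
\nu\,\xi_{q,3}(G)\ge\sum_vx_v\psi_{q-1}(G_v)-\sum_vx_vf(v)\nabla_3(v)+\sum_{vw\in E}x_vx_wc(vw)a(vw)_-.
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:flink},
\begin{align*}
\sum_vx_v\Phi_{q-1}(G_v)&=\frac12\sum_v\sum_{w\in N(v)}x_vx_w\bigl(f(w)+c(vw)\bigr)a(vw)_+\\
&\ge\sum_{vw\in E}x_vx_wc(vw)a(vw)_+.
\end{align*}
Substitute this into Lemma~\ref{lm:ident}(iii), and use $a_+-a=a_-$ and $R(G)\ge0$.
\end{proof}

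\begin{lemma}\label{lm:lower}
Let $G\in\CA_q$, let $v$ be a vertex and put $h:=h(v)$. Obtain $G'$ by lowering $x_v$ by $t\in(0,x_v]$. Then
\begin{itemize}
\item[(i)] $\nabla_3(v)\ge\sigma+\theta h$;
\item[(ii)] $\psi_q(G)-\psi_q(G')\ge t(\sigma-|h|)$;
\item[(iii)] if $v$ is heavy, then $G'\in\CA_q$, $\sigma_q(G')>\sigma_q(G)$ and $\psi_q(G)-\psi_q(G')\ge th^2/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:musigma} to $G_v$, and use~\eqref{eq:linkq} and~\eqref{eq:fGv}. This gives
\begin{equation}\label{eq:nabla}
2\nabla_3(v)=h(1+h)+\rho(v)+f(N(v)).
\end{equation}
We have $x(K_v)=\theta-h$ and $f(K_v)\le f(G)=\theta(1-\theta)-2\sigma$. So~\eqref{eq:rho} gives $\rho(v)\ge2\sigma+(2\theta-1)h-h^2$, that is,
\begin{equation}\label{eq:hrho}
h(1+h)+\rho(v)\ge2\sigma+2\theta h.
\end{equation}
Together with~\eqref{eq:nabla}, this proves (i).

Now compare $\Phi_q(G)$ with $\Phi_q(G')$. For $w\in K_v$, the surplus $f(w)$ increases and $h(w)$ does not change. For $w\in N(v)$, the surplus does not change and $h(w)$ decreases by $t$. Allowing for the weight removed from $v$, and using $f(v)<1$, we get
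$$
\Phi_q(G)-\Phi_q(G')\le\frac t2\bigl(h_++f(N(v))\bigr).
$$
Since $\xi_{q,3}(G)-\xi_{q,3}(G')=t\nabla_3(v)$, equation~\eqref{eq:nabla} yields
\begin{equation}\label{eq:psidrop}
\psi_q(G)-\psi_q(G')\ge\frac t2\bigl(h(1+h)+\rho(v)-h_+\bigr).
\end{equation}
By~\eqref{eq:hrho} and $0\le\theta\le1$, this is at least $t(\sigma-|h|)$, proving (ii).

Finally let $h>0$. Then $\nu(G')\ge d(v)>q+1$, so $G'\in\CA_q$. Also $\sigma_q(G')=\sigma_q(G)+th$, and the right-hand side of~\eqref{eq:psidrop} is at least $th^2/2$. This proves (iii).
\end{proof}

\section{The proof of Theorem~\ref{thm:w}}\label{sec:proof}

We use induction on the number of vertices, for all $q$ at once. If some vertex has $\nabla_3(v)\ge0$, then we lower its weight until it disappears or the clique density theorem applies. Otherwise every link lies in $\CS_{q-1}$, and we sum the induction hypothesis over the links. We do this first for triangles, where the correction term is needed, and then for larger cliques. The cases of equality are found by checking when every term in Lemma~\ref{lm:key} vanishes.

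\begin{lemma}\label{lm:slide}
Let $G\in\CS_q$ and $r\ge3$, and suppose that $\nabla_r(v)\ge0$. Then either $\xi_{q,r}(G)\ge0$, or $G-v\in\CS_q$ and $\xi_{q,r}(G)\ge\xi_{q,r}(G-v)$.
\end{lemma}

\begin{proof}
Lower $x_v$ continuously, and stop as soon as $\sigma=0$ or $x_v=0$. The excess does not increase, and the final graph lies in $\CS_q$ by $(*)$. If it has $\sigma=0$, then its excess is non-negative by Lemma~\ref{lm:dense}. Otherwise it is $G-v$.
\end{proof}

\begin{proposition}\label{pr:tri}
For all $q\ge0$ and $G\in\CS_q$ we have $\psi_q(G)\ge0$. In particular, $\xi_{q,3}(G)\ge0$.
\end{proposition}

\begin{proof}
Assume that the statement holds for all graphs with fewer vertices. If $G$ has a heavy vertex $v$, then Lemma~\ref{lm:lower}(iii) gives $G-v\in\CS_q$ and $\psi_q(G)\ge\psi_q(G-v)\ge0$.

So suppose that no vertex is heavy. Then $\psi_q(G)=\xi_{q,3}(G)$. Since $\xi_{0,3}(G)=\kappa_3(G)\ge0$, we may assume that $q\ge1$. If $\nabla_3(v)\ge0$ for some $v$, then we are done by Lemma~\ref{lm:slide} and induction. Otherwise, \eqref{eq:sparselink} and induction give $\psi_{q-1}(G_v)\ge0$ for all $v$, and also $-f(v)\nabla_3(v)\ge0$. Lemma~\ref{lm:key} now shows that $\xi_{q,3}(G)\ge0$.
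\end{proof}

The next lemma is our strictness estimate for vertices. It shows that vertices which are heavy, or nearly so, have a linear cost.

\begin{lemma}\label{lm:strict}
Let $G\in\CS_q$ with $\sigma_q(G)\ge\eta>0$, and let $B:=\{v:h(v)\ge-\eta/8\}$. Then $x(B)\le256\,\nu\,\eta^{-3}\psi_q(G)$.
\end{lemma}

\begin{proof}
Remove total weight $\tau:=\min\{x(B),\eta/8\}$ from the vertices of $B$, one vertex at a time. Degrees fall by at most $\tau$, so throughout the process we have $h\ge-\eta/4$ on $B$. Hence $\sigma\ge\eta-\tau\eta/4\ge\eta/2$ throughout, and the graph stays in $\CS_q$ by $(*)$.

Consider a step which lowers $x_v$ by $t$. If $h(v)\le\eta/4$ at that time, then $\psi_q$ drops by at least $t\eta/4$, by Lemma~\ref{lm:lower}(ii). Otherwise it drops by at least $t\eta^2/32$, by Lemma~\ref{lm:lower}(iii). The final value of $\psi_q$ is non-negative by Proposition~\ref{pr:tri}, so $\psi_q(G)\ge\tau\eta^2/32$. The lemma follows because $\tau\ge x(B)\eta/(8\nu)$.
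\end{proof}

To pass to larger cliques, we compare $\nabla_r$ with $\nabla_3$.

\begin{lemma}\label{lm:sign}
Let $q\ge1$, $r\ge3$ and $G\in\CA_q$. Suppose that Theorem~\ref{thm:w}(i) holds for all graphs with fewer vertices than $G$. Then every vertex $v$ with $\nabla_3(v)\ge0$ satisfies
$$
\nabla_r(v)\ge2^{3-r}\binom{q-1}{r-3}\min\left\{\nabla_3(v),\tfrac15\right\}.
$$
\end{lemma}

\begin{proof}
Put $g:=\nabla_3(v)$ and $h:=h(v)$. If $v$ is not heavy, then $G_v\in\CA_{q-1}$, and the bound follows from~\eqref{eq:linkq-1} and Lemma~\ref{lm:dense}(i).

If $v$ is heavy, then $G_v\in\CA_q$ and $\sigma_q(G_v)=h-g$ by~\eqref{eq:linkq}. When $g\le h$ we have $G_v\in\CS_q$, so $\xi_{q,r-1}(G_v)\ge0$, and~\eqref{eq:linkq} gives $\nabla_r(v)\ge\binom q{r-3}g$. When $g>h$, Lemma~\ref{lm:dense}(i) and~\eqref{eq:linkq} give
$$
\nabla_r(v)\ge\binom q{r-3}\left(h+2^{3-r}\min\left\{g-h,\tfrac15\right\}\right).
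$$
Each of these bounds is at least the stated one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:w}]
We prove (i) by induction on the number of vertices, for all $q$ and $r$. The case $q=0$ is trivial, since $\xi_{0,r}(G)=\kappa_r(G)$. Let $q\ge1$. If $\nabla_3(v)\ge0$ for some $v$, then $\nabla_r(v)\ge0$ by Lemma~\ref{lm:sign}, and we are done by Lemma~\ref{lm:slide} and induction. Otherwise every link lies in $\CS_{q-1}$ by~\eqref{eq:sparselink}, so $\xi_{q-1,r-1}(G_v)\ge0$ for all $v$. Lemma~\ref{lm:ident}(i) and Proposition~\ref{pr:tri} now give $\xi_{q,r}(G)\ge0$. This proves (i), and from now on Lemma~\ref{lm:sign} holds unconditionally.

We prove (ii) by induction on $q$. If $q=0$, then $r=3$ and $G$ is triangle-free. So let $q\ge1$, and note that $\binom{q-1}{r-3}\ge1$.

Since $\sigma>0$, slightly lowering any weight keeps the graph in $\CS_q$. By (i), it follows that $\nabla_r(v)\le0$ for all $v$. Hence $\nabla_3(v)\le0$ for all $v$ by Lemma~\ref{lm:sign}, and all links lie in $\CS_{q-1}$. By (i) and Lemma~\ref{lm:ident}(i), we get $\xi_{q,3}(G)=0$. Every term on the right of Lemma~\ref{lm:key} is non-negative, so all of them vanish.

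By Lemma~\ref{lm:ident}(ii), there is a vertex $v$ with $\nabla_3(v)<0$. For this vertex we have
$$
f(v)=0,\qquad\psi_{q-1}(G_v)=0,\qquad\sigma_{q-1}(G_v)>0.
$$
Lemma~\ref{lm:strict}, applied to $G_v$, shows that $a(vw)<0$ for all $w\in N(v)$. This has two consequences. First, $c(vw)=0$ for all $w\in N(v)$, so $G$ is the join of $G[K_v]$ and $G_v$, where $x(K_v)=1$. Second, $\Phi_{q-1}(G_v)=0$, so $\xi_{q-1,3}(G_v)=0$. By induction, $G_v$ is the join of $q-1$ independent sets of weight $1$ and a triangle-free graph $J$, which has weight $1+\theta$.

The clique polynomial of $G$ is therefore
$$
\left(1+z+e(K_v)z^2+\kappa_3(K_v)z^3+\cdots\right)(1+z)^{q-1}\left(1+(1+\theta)z+e(J)z^2\right).
$$
Comparing it with $P_q(G;z)$ gives $\mu_q(G)=e(J)+e(K_v)$, and then
$$
0=\xi_{q,3}(G)=\theta e(K_v)+\kappa_3(K_v).
$$
As $\theta>0$, the set $K_v$ is independent. This completes the proof.
\end{proof}

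\section{Applications to the minimum degree problem}\label{sec:app}

\subsection{Proof of Theorem~\ref{thm:Lo}}

Define $m$ by $e(G)=\ell_2(m)$. By~\eqref{eq:translate} we have $m\ge m_0$, and $m_0\le bs$ because $s\le b$. Theorem~\ref{thm:main} (if $m\le bs$) and Lemma~\ref{lm:dense}(i) (if $m\ge bs$) give
\begin{equation}\label{eq:final}
\kappa_r(G)\ge\ell_r(\min\{m,bs\})\ge\ell_r(m_0).
\end{equation}
The graphs named in Conjecture~\ref{cj:Lo} attain this bound. Conversely, suppose that $r\le p+1$ and $\kappa_r(G)=\ell_r(m_0)$. For these $r$ the function $\ell_r$ is strictly increasing.

If $s<b$, then $m_0<bs$, so~\eqref{eq:final} forces $m=m_0$. By Theorem~\ref{thm:main}(ii) we have $G\in\CH(n,\delta)$, and $J$ is $s$-regular because it has $m_0$ edges.

If $s=b$, then $r!\,\ell_r(m_0)=\prod_{j=0}^{r-1}(n-jb)$, and all the factors are positive. Every $j$-clique has at least $n-jb$ common neighbours. So equality implies that each vertex has exactly $b$ non-neighbours, and that adjacent vertices have no common non-neighbour. Thus non-adjacency is an equivalence relation with classes of size $b$. This means that $G$ is the member of $\CH(n,\delta)$ with $J=K_{b,b}$.\qed

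\subsection{Proof of Theorem~\ref{thm:stab}}

We make the proof of Theorem~\ref{thm:w}(ii) quantitative. The aim is to find a vertex $v$ such that symmetrising at $v$ changes pairs of total weight only $O(\eps)$, and then to continue inside $G_v$.

\begin{proposition}\label{pr:stab}
For all $q\ge0$ and $\eta>0$ there is $C$ such that the following holds. Let $3\le r\le\max\{3,q+2\}$ and $\eps\ge0$. Suppose that $G\in\CS_q$ satisfies $\sigma_q(G)\ge\eta$, $\xi_{q,r}(G)\le\eps$ and $f(G)\le\eps$. Then there is a partition $V=V_1\cup\dots\cup V_q\cup U$ such that $\kappa_3(U)\le C\eps$ and, for all $i$,
$$
1-C\eps\le x(V_i)\le1\qquad\text{and}\qquad e(V_i)+\overline e(V_i,V\setminus V_i)\le C\eps.
$$
\end{proposition}

\begin{proof}
We use induction on $q$. For $q=0$, take $U=V$. Let $q\ge1$. All implicit constants below depend only on $q$ and $\eta$. Since $\nu\le q+2$, all clique counts, excesses and derivatives that occur are $O(1)$. We may assume that $\eps$ is small, as otherwise we can take every $V_i$ to be empty. Put
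$$
y_v:=\min\left\{\nabla_3(v)_+,\tfrac15\right\},
$$
and note that $\nabla_3(v)_+=O(y_v)$.

\begin{claim}\label{cl:grad}
We have $Y:=\sum_vx_vy_v^2=O(\eps)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\tau>0$ be a small constant, and obtain $G'$ by replacing each $x_v$ by $(1-\tau y_v)x_v$. Along the way $\sigma$ changes by $O(\tau)$, so $G'\in\CS_q$ by $(*)$. The second partial derivatives of $\xi_{q,r}$ with respect to the weights are $O(1)$. So Theorem~\ref{thm:w}(i) and Taylor's formula give
$$
0\le\xi_{q,r}(G')\le\eps-\tau\sum_vx_vy_v\nabla_r(v)+O(\tau^2)\Bigl(\sum_vx_vy_v\Bigr)^2.
$$
By Lemma~\ref{lm:sign} and the Cauchy--Schwarz inequality, the right-hand side is at most $\eps-2^{3-r}\tau Y+O(\tau^2)Y$. The claim follows if $\tau$ is small enough.
\end{proof}

\begin{claim}\label{cl:links}
For every vertex $v$, both $\xi_{q-1,r-1}(G_v)$ and $\psi_{q-1}(G_v)$ are at least $-O(y_v^2)$.
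\end{claim}

\begin{proof}[Proof of Claim]
If $\nabla_3(v)\le0$, then $G_v\in\CS_{q-1}$ and both quantities are non-negative. If $h(v)\ge-\eta/2$, then $y_v\ge\eta/2$ by Lemma~\ref{lm:lower}(i), and the claim is trivial.

In the remaining case, $G_v\in\CA_{q-1}$ has $\theta_{q-1}(G_v)\le1-\eta/2$ and $\sigma_{q-1}(G_v)=-\nabla_3(v)<0$. The first bound now follows from Lemma~\ref{lm:dense}(ii). For the second, delete heavy vertices from $G_v$ (with parameter $q-1$) one at a time until none is left. By Lemma~\ref{lm:lower}(iii), the graph stays in $\CA_{q-1}$, the values of $\psi_{q-1}$ and $\theta_{q-1}$ do not increase, and $\sigma_{q-1}$ does not decrease. The final graph has $\psi_{q-1}=\xi_{q-1,3}$. This is non-negative if the graph lies in $\CS_{q-1}$, and is at least $-O(y_v^2)$ otherwise, by Lemma~\ref{lm:dense}(ii).
\end{proof}The two claims and Lemma~\ref{lm:ident}(i) give $\xi_{q,3}(G)=O(\eps)$. Define
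$$
W(v):=\psi_{q-1}(G_v)_++f(v)+\sum_{w\in N(v)}x_wc(vw)a(vw)_-\ \ge0.
$$
Since $f(G)\le\eps$, we have $\sum_vx_vf(v)|\nabla_3(v)|=O(\eps)$. So Lemma~\ref{lm:key} and the two claims give
\begin{equation}\label{eq:W}
\sum_vx_vW(v)=O(\eps).
\end{equation}

Let $\eta':=\eta/(4(q+2))$ and $A:=\{v:\nabla_3(v)\le-\eta'\}$. Every vertex satisfies $-\nabla_3(v)=\sigma_{q-1}(G_v)\le1/8$. As $\eps$ is small, Lemma~\ref{lm:ident}(ii) shows that
$$
\frac\eta2\le-\sum_vx_v\nabla_3(v)\le\frac{x(A)}8+\nu\eta'.
$$
Thus $x(A)\ge2\eta$. By~\eqref{eq:W}, we can fix $v\in A$ with $W(v)=O(\eps)$. Its link lies in $\CS_{q-1}$ and has $\sigma_{q-1}(G_v)\ge\eta'$.

Let $B:=\{w\in N(v):a(vw)\ge-\eta'/8\}$. Lemma~\ref{lm:strict}, applied to $G_v$, gives $x(B)=O(\eps)$. Since $c(vw)\le1$, we conclude that
$$
\rho(v)\le x(B)+\frac{8W(v)}{\eta'}=O(\eps).
$$
Also, $x(K_v)=1-f(v)$ with $0\le f(v)=O(\eps)$, and~\eqref{eq:rho} gives $2e(K_v)\le\rho(v)+f(G)=O(\eps)$. So $V_q:=K_v$ has the required properties.

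All heavy vertices of $G_v$ lie in $B$, so $\Phi_{q-1}(G_v)\le x(B)$ and hence $\xi_{q-1,3}(G_v)=O(\eps)$. By~\eqref{eq:fGv}, we also have $f(G_v)=O(\eps)$. The induction hypothesis, applied to $G_v$ with $r=3$ and $\eta'$, now provides $V_1,\dots,V_{q-1}$ and $U$. The non-edges between these sets and $V_q$ have total weight $\rho(v)=O(\eps)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Implicit constants now depend on $p$ and $\gamma$. By increasing $C$, we may assume that $\eps$ is small. Define $m$, $q$ and $G^*$ as in~\eqref{eq:translate}. We have $bs-m_0=s(b-s)/2\ge\gamma^2b^2/2$, and the slope of $\ell_r$ is at least $b^{r-2}$. So~\eqref{eq:final} implies that $m<bs$ and $m-m_0=O(\eps b^2)$. Hence $G^*\in\CS_q$, with
$$
\sigma_q(G^*)\ge\gamma^2/4,\qquad f(G^*)=O(\eps),\qquad\xi_{q,r}(G^*)=O(\eps).
$$
Take the partition given by Proposition~\ref{pr:stab}. Move $O(\eps n)$ vertices out of $U$ so that each $V_i$ has exactly $b$ vertices. Then delete the edges inside each $V_i$, and add the missing edges between $V_i$ and its complement. This changes $O(\eps n^2)$ adjacencies, and what remains of $U$ spans $O(\eps n^3)$ triangles.
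\end{proof}

\section{Concluding remarks}\label{sec:end}

We have proved Lo's conjecture, and extended the clique density theorem to graphs with a prescribed minimum degree. When $b+s$ is odd, there need not be an $s$-regular triangle-free graph on $b+s$ vertices. In that case, for $r\le p+1$, Theorem~\ref{thm:Lo} shows that $\ell_r(m_0)$ is not attained. The minimum then exceeds it by $O_r(n^{r-1})$, and we do not determine its exact value in general.

Theorem~\ref{thm:stab} concerns only the endpoint $m=m_0$. It would be interesting to know whether a linear stability bound holds for every $m$ with $bs-m=\Omega(n^2)$. The main obstacle in our proof is the term $\sum_vx_vf(v)\nabla_3(v)$ in Lemma~\ref{lm:key}, which we bound using the fact that $G$ is almost regular.

\begin{thebibliography}{99}

\bibitem{Bollobas76}
B.~Bollob\'as, \emph{On complete subgraphs of different orders}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 19--24.

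\bibitem{CGLTY26}
Y.-H.~Chen, S.-C.~Gong, C.~Lu, Z.~Tu and L.-T.~Yuan, \emph{The maximum number of triangles in regular graphs}, arXiv:2610.39461 (2026).

\bibitem{CR14}
J.~Cutler and A.~J.~Radcliffe, \emph{The maximum number of complete subgraphs in a graph with given maximum degree}, J. Combin. Theory Ser. B \textbf{104} (2014), 60--71.

\bibitem{Erdos55}
P.~Erd\H{o}s, \emph{Some theorems on graphs}, Riveon Lematematika \textbf{9} (1955), 13--17.

\bibitem{KLPS20}
J.~Kim, H.~Liu, O.~Pikhurko and M.~Sharifzadeh, \emph{Asymptotic structure for the clique density theorem}, Discrete Anal. (2020), Paper No.~19.

\bibitem{LLZ26}
H.~Li, H.~Liu and Y.~Zhang, \emph{A higher-order clique density theorem}, arXiv:2607.06545 (2026).

\bibitem{LPSS23}
H.~Liu, O.~Pikhurko, M.~Sharifzadeh and K.~Staden, \emph{Stability from graph symmetrisation arguments with applications to inducibility}, J. London Math. Soc. \textbf{108} (2023), 1121--1162.

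\bibitem{LPS20}
H.~Liu, O.~Pikhurko and K.~Staden, \emph{The exact minimum number of triangles in graphs with given order and size}, Forum Math. Pi \textbf{8} (2020), e8.

\bibitem{Lo12}
A.~Lo, \emph{Cliques in graphs with bounded minimum degree}, Combin. Probab. Comput. \textbf{21} (2012), 457--482.

\bibitem{LS83}
L.~Lov\'asz and M.~Simonovits, \emph{On the number of complete subgraphs of a graph II}, Studies in Pure Mathematics, Birkh\"auser, 1983, 459--495.

\bibitem{MWZ26}
J.~Ma, T.~Wang and T.~Zhu, \emph{On clique-to-clique densities}, arXiv:2606.31967 (2026).

\bibitem{MS65}
T.~S.~Motzkin and E.~G.~Straus, \emph{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. \textbf{17} (1965), 533--540.

\bibitem{Nikiforov11}
V.~Nikiforov, \emph{The number of cliques in graphs of given order and size}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1599--1618.

\bibitem{PR17}
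O.~Pikhurko and A.~Razborov, \emph{Asymptotic structure of graphs with the minimum number of triangles}, Combin. Probab. Comput. \textbf{26} (2017), 138--160.

\bibitem{Razborov08}
A.~Razborov, \emph{On the minimal density of triangles in graphs}, Combin. Probab. Comput. \textbf{17} (2008), 603--618.

\bibitem{Reiher16}
C.~Reiher, \emph{The clique density theorem}, Ann. of Math. \textbf{184} (2016), 683--707.

\bibitem{Zykov49}
A.~A.~Zykov, \emph{On some properties of linear complexes}, Mat. Sbornik \textbf{24(66)} (1949), 163--188.

\end{thebibliography}

\end{document}
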